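\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\TV}{\mathrm{TV}}

\begin{document}

\title[Diffusion of most orbits]{Ergodicity and Diffusion of Most Orbits in Analytic
Nearly Integrable Systems with Many Degrees of Freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $n$ rotators kicked by a real-analytic potential, drawn once from a
Gaussian measure and modulated in time with two frequencies. The perturbation may
be exponentially small in $n$ on a complex strip of fixed width, and the
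modulation may be doubly exponentially small.

We prove that, with probability at least $1-e^{-\gamma n}$, a single ergodic
component occupies all but a fraction $e^{-\gamma n}$ of the phase space. On this
component the $2n$ Lyapunov exponents of the rotators are non-zero, and along
almost every orbit each of the $n$ actions is unbounded.

The proof shows that pseudo-orbits with small random jumps forget their starting
point, and that a typical jump is shadowed within one ergodic component. It uses
neither normal forms nor normally hyperbolic invariant manifolds.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that Arnold diffusion becomes the behavior of most orbits
when the number of degrees of freedom is large. The system is given by the
Hamiltonian
\begin{equation}\label{eq:H}
H=\tfrac12|p|^2+\eps\sum_{j\in\Z}\delta(t-j)\,V(q,\theta+j\omega),
\qquad (q,p)\in\T^n\times\R^n,\quad \theta,\omega\in\T^2 .
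\end{equation}
The potential $V$ is a sample of a Gaussian measure on real-analytic functions,
and its dependence on $\theta$ has an amplitude $\mu$ that can be extremely
small. Once $V$ is drawn, the dynamics is deterministic.

The question is older than Arnold's example \cite{Arnold}. Fermi \cite{Fermi}
argued that a typical weak coupling should make an integrable system ergodic. For
fixed $n$ and $\eps\to0$, KAM theory refutes this. What remains plausible is that
the regular motions lose their weight as $n$ grows, and that one chaotic component
takes over the phase space. There is numerical evidence for this picture
\cite{FroeschleS,FalcioniMV}. We prove it for \eqref{eq:H}.

Our results are the following. Here $\gamma>0$ does not depend on $n$, we assume
$e^{-\gamma n}\le\eps\le1$ and $\exp(-e^{\gamma n})\le\mu\le1$, and an
exponentially unlikely set of potentials is excluded.

(i) There is an ergodic component of relative Lebesgue measure at least
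$1-e^{-\gamma n}$. It has $n$ positive and $n$ negative Lyapunov exponents. See
Theorem \ref{thm:main}.

(ii) Along almost every orbit of this component every action is unbounded. This
holds even when the perturbation is exponentially small in the analytic norm. See
Theorem \ref{thm:diffusion}.

(iii) These facts follow from two statements on pseudo-orbits. A small jump of the
momentum rarely changes the ergodic component (Lemma \ref{lem:shadow}), and a
moderate number of such jumps erases the memory of the initial point (Lemma
\ref{lem:spread}).

We point out some features and some limitations.
\begin{enumerate}
\item The conclusions concern infinite time and Lebesgue measure. The component
is ergodic in the exact sense.
\item The perturbation is analytic and is typical in the sense of measure.
\item The number $n$ must be large, and the potential couples all the rotators
to one another. We say nothing about short-range lattices.
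\item We have not been able to treat the purely periodic case $\mu=0$. The
essential use of the modulation is in Lemma \ref{lem:wegner}. A weaker statement
that holds for $\mu=0$ is proved in Remark \ref{rem:periodic}.
\end{enumerate}

We now compare these results with earlier work.

Our starting point is the scheme of Gidea, de la Llave and Seara \cite{GLS}. They
find pseudo-orbits whose jumps connect the past of one orbit to the future of
another, and then use recurrence and shadowing to obtain true orbits. Their jumps
are given by the scattering map of a normally hyperbolic invariant manifold, so
they are available only near a set of measure zero. Our jumps are available at
most points of the phase space, and the role of recurrence is played by the
equality of forward and backward time averages.

For a priori stable systems, diffusing orbits were obtained in the smooth convex
case in \cite{BKZ,KZ,ChengXue}. The recent preprint \cite{Gulkanov} treats generic
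analytic systems with three or more degrees of freedom. These works keep $n$ fixed
and let $\eps\to0$. They construct particular orbits, in a regime where most
orbits lie on KAM tori. Marco and Sauzin \cite{MarcoS} built Gevrey examples with
wandering domains. For Gaussian potentials, \cite{EncisoPR} proves the coexistence
of horseshoes and invariant tori.

Much less is known about chaos on sets of positive volume. Berger and Turaev
\cite{BergerT} create positive metric entropy by special smooth perturbations of
surface maps. Blumenthal, Xue and Young \cite{BXY} obtain positive exponents for
the standard map with noise drawn anew at each step. Positive metric entropy of the
standard map at large parameters is the subject of the recent preprints
\cite{OpenAI,Slijepcevic}. We know of no earlier proof that a typical analytic
nearly integrable system has an ergodic component of almost full measure.

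Several of our tools come from probability and spectral theory. Comparing a motion
that does not revisit its past with a Markov process goes back to Kesten and
Papanicolaou \cite{KestenP}. Lemma \ref{lem:initial} adapts Schenker's fluctuation
argument for band matrices \cite{Schenker}. Deriving a Wegner estimate from the
interpolation error of a Gaussian function on a torus is an idea of Chulaevsky and
Sodin \cite{ChulaevskyS}. The resolvent iteration is that of \cite{FrohlichS}, and
related ways of passing from finite to infinite time without independence appear in
\cite{Krueger,ShamisS}. Subsection \ref{sec:shadow} is a finite-time form of Hopf's
argument. The entropy step in Subsection \ref{sec:spread} follows \cite{BDKY}.

The paper is organized as follows. Section \ref{sec:background} describes the model
and recalls standard facts. Section \ref{sec:main} states the main theorem and the
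two lemmas on pseudo-orbits. Section \ref{sec:diffusion} gives the application to
diffusion. Section \ref{sec:proofs} contains the proofs. Auxiliary facts on Gaussian
fields and on interpolation are in the appendices.

\section{Background}\label{sec:background}

\subsection{Kicked rotators with a Gaussian potential}

Let $\T=\R/2\pi\Z$. Fix $\sigma>0$, and put $r=e^{-2\sigma}$ and
$\beta=(1-r)/(1+r)<1$. For $k\in\Z^d$ let $\varpi(k)=\prod_j\beta r^{|k_j|}$. This
is a probability on $\Z^d$. With independent standard normal variables
$\xi_k,\xi_k'$, define
\[
W_d(y)=\sum_{k\in\Z^d}\sqrt{\varpi(k)}\,\big(\xi_k\cos k\cdot y+\xi_k'\sin k\cdot y\big),
\qquad y\in\T^d .
\]
Almost surely $W_d$ is analytic for $\max_j|\mathrm{Im}\,y_j|<\sigma$. Its
covariance is $\prod_j\kappa(y_j-y_j')$, where
\[
\kappa(u)=\frac{(1-r)^2}{1-2r\cos u+r^2}\in(0,1].
\]
Let $V_0,V_1$ be independent, with the laws of $W_n$ and $W_{n+2}$, and set
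\[
V(q,\theta)=\sqrt{1-\mu^2}\,V_0(q)+\mu V_1(q,\theta).
\]
The covariance of $V$ is $K(q-q')\chi(\theta-\theta')$, where
$K(q)=\prod_j\kappa(q_j)$ and $0<\chi\le1=\chi(0)$. The symbols $\nabla,D^2,D^3$
always denote derivatives in $q$.

We fix $\omega\in\T^2$ such that the rotation by $\omega$ is ergodic and, for some
$\alpha>0$,
\begin{equation}\label{eq:dioph}
\mathrm{dist}(t\omega,0)\ge\alpha|t|^{-2/3}\quad\text{for all }t\in\Z\setminus\{0\}.
\end{equation}
Almost every $\omega$ has these properties.

The map associated with \eqref{eq:H} is $F=F_0$, where for $\zeta\in\R^n$
\[
F_\zeta(q,p,\theta)=(q+p',\,p',\,\theta+\omega),\qquad p'=p-\eps\nabla V(q,\theta)+\zeta .
\]
These maps commute with the translations of $p$ by $2\pi\Z^n$. We let them act on
\[
M=\T^n\times(\R^n/4\pi\Z^n)\times\T^2,
\]
where they preserve the normalized Lebesgue measure $\Leb$. The period $4\pi$ is
useful in Section \ref{sec:diffusion}, where we also descend to the period $2\pi$.
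The sets $\{\theta=\mathrm{const}\}$ are called \emph{fibers}.

\subsection{Pseudo-orbits and Green's functions}

A \emph{pseudo-orbit} with jumps $\zeta_t$ is a sequence $x_t=(q_t,p_t,\theta_t)$
with $x_{t+1}=F_{\zeta_t}(x_t)$. After lifting, $p_t=q_t-q_{t-1}$ and
\begin{equation}\label{eq:newton}
q_{t+1}-2q_t+q_{t-1}=-\eps\nabla V(q_t,\theta_t)+\zeta_t .
\end{equation}
A random pseudo-orbit is \emph{uniform} if $x_0$ has law $\Leb$ and if $V$, $x_0$
and the sequence of jumps are independent. Since each $F_\zeta$ preserves $\Leb$,
every $x_t$ then has law $\Leb$ and is independent of $V$ and the jumps.

The linearization of \eqref{eq:newton} is $Ju=0$, where
\[
(Ju)_t=B_tu_t-u_{t+1}-u_{t-1},\qquad B_t=2\,\Id-\eps D^2V(q_t,\theta_t).
\]
For an interval $I=(a,b)=\{a+1,\dots,b-1\}$, of length $b-a$, let $J_I$ be the
symmetric matrix obtained by imposing $u_a=u_b=0$. Let $G_I=J_I^{-1}$, with
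$n\times n$ blocks $G_I(t,s)$ extended by zero outside $I$. Along uniform
pseudo-orbits these inverses exist almost surely, by Lemma \ref{lem:wegner}. Put
\[
g(a,b)=\|G_{(a,b)}(a+1,b-1)\|.
\]
For $t\in I=(a,b)\subset\Lambda$ the resolvent identity reads
\begin{equation}\label{eq:resolvent}
G_\Lambda(t,s)=G_I(t,s)+G_I(t,a+1)G_\Lambda(a,s)+G_I(t,b-1)G_\Lambda(b,s).
\end{equation}
Together with its transpose, it gives for $a+1<t<b-1$
\begin{gather}
\|G_I(t,a+1)\|\le\|G_I\|\,g(a,t),\qquad \|G_I(t,b-1)\|\le\|G_I\|\,g(t,b),\label{eq:edge}\\
g(a,b)\le g(a,t)\,\|G_I\|\,g(t,b).\label{eq:submult}
\end{gather}
Block elimination, with $\Gamma_{a+1}=B_{a+1}$ and $\Gamma_t=B_t-\Gamma_{t-1}^{-1}$,
gives
\begin{equation}\label{eq:product}
G_I(a+1,b-1)=\Gamma_{a+1}^{-1}\cdots\Gamma_{b-1}^{-1},\qquad
\det J_I=\prod_{t\in I}\det\Gamma_t .
\end{equation}
Finally, a solution of $Ju=0$ with $u_a=0$ satisfies
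\begin{equation}\label{eq:transfer}
u_{a+1}=G_I(a+1,b-1)\,u_b .
\end{equation}
In particular the map $u_{a+1}\mapsto u_b$ has determinant $\det J_I$.

\subsection{Time averages and ergodic components}

Write $A_T^\pm\varphi=T^{-1}\sum_{t=0}^{T-1}\varphi\circ F^{\pm t}$. By Birkhoff's
theorem, for almost every $x$ there is a probability measure $e(x)$ such that both
$A_T^+\varphi(x)$ and $A_T^-\varphi(x)$ tend to $\int\varphi\,de(x)$ for all
continuous $\varphi$. The map $e$ is $F$-invariant. If a level set of $e$ has
positive measure, then the restriction of $\Leb$ to it is ergodic.

We also use the maximal ergodic inequality: for $w\ge0$ and $u>0$,
\begin{equation}\label{eq:maximal}
\Leb\Big\{\sup_{L\ge0}\frac1{2L+1}\sum_{|s|\le L}w\circ F^s>u\Big\}
\le\frac2u\int w\,d\Leb .
\end{equation}

\section{Main results}\label{sec:main}

\subsection{An ergodic component of almost full measure}

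\begin{thm}\label{thm:main}
Let $\sigma$ and $\omega$ be as above. There exist $\gamma>0$ and $n_0$ with the
following property. Let $n\ge n_0$, $N=e^{\gamma n}$, and
\begin{equation}\label{eq:range}
N^{-1}\le\eps\le1,\qquad e^{-N}\le\mu\le1 .
\end{equation}
Then, with probability at least $1-N^{-1}$, there is an $F$-invariant set
$E\subset M$ such that:
\begin{itemize}
\item[(i)] $\Leb(E)\ge1-N^{-1}$, and the restriction of $\Leb$ to $E$ is ergodic;
\item[(ii)] almost everywhere on $E$, the derivative of $F$ along the fibers has
$n$ Lyapunov exponents $\ge\frac12N^{-13}$ and $n$ exponents $\le-\frac12N^{-13}$.
\end{itemize}
\end{thm}

In particular the theorem applies to any fixed $\eps,\mu\in(0,1]$ as $n\to\infty$.
The KAM tori have total measure at most $N^{-1}$. By Pesin's formula \cite{Pesin},
which equates the metric entropy of a smooth volume-preserving diffeomorphism with
the integral of the sum of its positive exponents, $F$ has positive metric entropy.

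\subsection{Shadowing and spreading of pseudo-orbits}

The following scales are used throughout. No attempt is made to optimize them.
\[
\lambda=N^{-13},\qquad R_0=\lceil N^{60}\rceil,\qquad \ell=R_0^{-40}.
\]
A \emph{noisy orbit} is a pseudo-orbit with independent jumps of law
$\mathcal N(0,\ell^2\Id)$. For a given $V$ it is a Markov chain. We write
$P_V^t(x,\cdot)$ for its law at time $t$ when it starts at $x$.

In the next two lemmas $\gamma$ is small, $n$ is large, and \eqref{eq:range} holds.
Probabilities and expectations include the choice of $V$.

\begin{lem}[Shadowing Lemma for a Small Jump]\label{lem:shadow}
Let $V$, $x$, $\zeta$ be independent, with $x$ of law $\Leb$ and $\zeta$ of law
$\mathcal N(0,\ell^2\Id)$. Then
\[
\PP\big(e(F_\zeta x)\ne e(x)\big)\le N^{-40}.
\]
Moreover, with probability at least $1-N^{-40}$, the orbit of $x$ has $n$ fiber
exponents $\ge\lambda/2$.
\end{lem}

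\begin{lem}[Spreading Lemma for Noisy Orbits]\label{lem:spread}
There are positive integers $m,\tau$ with $m+\tau\le N^{11}$ such that the
following holds. Let $\theta$ be uniform in $\T^2$. Given $\theta$, let $x,x'$ be
independent and uniform in the fibers over $\theta$ and $\theta+m\omega$. Take all
of these independent of $V$. Then
\[
\E\,\big\|P_V^{\tau+m}(x,\cdot)-P_V^\tau(x',\cdot)\big\|_{\TV}\le2N^{-3}.
\]
\end{lem}

\begin{rem}
The jumps alone would need about $\ell^{-2}$ steps to cross $M$, and Lemma
\ref{lem:shadow} does not allow that many. The point of Lemma \ref{lem:spread} is
that the dynamics amplifies the jumps, so that far fewer are enough.
\end{rem}

\section{Existence of a large set of diffusing trajectories}\label{sec:diffusion}

We return to the cylinder, where $p\in\R^n$, and we write $p^j_t$ for the $j$-th
action at time $t$.

\begin{thm}\label{thm:diffusion}
Let $V$ and $E$ be as in the conclusion of Theorem \ref{thm:main}.
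\begin{itemize}
\item[(i)] Up to a null set, $E$ is invariant under the translations of $p$ by
$2\pi\Z^n$.
\item[(ii)] For almost every initial condition over $E$, and for every
$j=1,\dots,n$, we have $\sup_{t\ge0}|p^j_t|=\infty$.
\item[(iii)] For each measurable $S\subset M$, almost every orbit in $E$ visits $S$
with an asymptotic frequency that differs from $\Leb(S)$ by at most $e^{-\gamma n}$.
\end{itemize}
Furthermore, there is $\rho>0$ independent of $n$ such that, for
$\eps=e^{-\gamma n}$ and $n$ large, with probability at least $1-e^{-n}$,
\[
|\eps V|\le e^{-\gamma n/2}\quad\text{whenever all }
|\mathrm{Im}\,q_j|,\ |\mathrm{Im}\,\theta_j|\le\rho .
\]
\end{thm}

\begin{proof}
A translation of $p$ by an element of $2\pi\Z^n$ commutes with $F$, so it sends $E$
to an ergodic component of the same measure. Since $\Leb(E)>1/2$, the two coincide.
This proves (i).

The set where $(p^j_t)_{t\ge0}$ is bounded projects to an invariant subset of $M$.
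If (ii) fails, this subset contains almost all of $E$. Then
$\limsup_{t\to\infty}p^j_t$ modulo $4\pi$ is an invariant function on $E$, so it is
almost everywhere constant. But it changes by $2\pi$ when $p^j$ is translated by
$2\pi$, contradicting (i).

The frequency in (iii) is $\Leb(S\cap E)/\Leb(E)$. The last assertion is Lemma
\ref{lem:field}(d), with $\rho$ a small multiple of $\sqrt\gamma$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

The letters $c,C$ denote positive constants that depend only on $\sigma$ and
$\omega$. We take $n$ large depending on $\gamma$, so that any fixed power of $n$
is $o(N)$. A quantity is \emph{negligible} if it is at most $N^Ce^{-cn}$. Only
finitely many such bounds occur, and their constants do not involve $\gamma$. We
choose $\gamma$ last, so small that each of them is below the power of $N$ with
which it is compared.

\subsection{Proof of Theorem \ref{thm:main}}

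Let $x,x'$ be as in Lemma \ref{lem:spread}. Each of them has law $\Leb$. By Lemma
\ref{lem:shadow}, a noisy orbit starting from either one keeps the same value of
$e$ during $N^{11}$ steps, except with probability $N^{-29}$. We have
\begin{multline*}
\mathbf 1_{e(x)\ne e(x')}\le\|P_V^{\tau+m}(x,\cdot)-P_V^\tau(x',\cdot)\|_{\TV}\\
+P_V^{\tau+m}(x,\{e\ne e(x)\})+P_V^\tau(x',\{e\ne e(x')\}).
\end{multline*}
Hence $\PP(e(x)\ne e(x'))\le3N^{-3}$.

Fix $V$, and let $\pi_\theta$ be the image under $e$ of the Lebesgue measure of the
fiber over $\theta$. Since $e\circ F=e$, we have $\pi_{\theta+\omega}=\pi_\theta$.
The rotation is ergodic, so $\pi_\theta=\pi:=e_*\Leb$ for almost every $\theta$.
Therefore $\PP(e(x)=e(x')\mid V)$ is the sum of the squared masses of the atoms of
$\pi$, which is at most the largest mass. By Markov's inequality, $\pi$ has an atom
of mass at least $1-N^{-1}$, except with probability $3N^{-2}$. Its preimage $E$
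satisfies (i).

By Lemma \ref{lem:shadow}, except with probability $2N^{-40}$, the set of points
with $n$ fiber exponents $\ge\lambda/2$ has measure at least $1/2$. This set is
invariant, so it contains almost all of $E$. The fiber maps are symplectic, so the
exponents come in opposite pairs. This gives (ii). \qed

\subsection{Comparison with a potential that is redrawn at each step}

We call $q,q'\in\T^n$ \emph{far} if $K(q-q')\le\beta^{n/2}$. The mean of $K$ is
$\beta^n$. So two points whose difference is uniform are far, except with
probability $\beta^{n/2}$.

The \emph{refreshed model} is obtained by replacing the functions
$V(\cdot,\theta_t)$ in \eqref{eq:newton} by independent copies $U_t$ of $W_n$.

\begin{lem}\label{lem:compare}
On a time interval of length at most $N^{400}$, consider one of the following
collections of random variables:
\begin{itemize}
\item[(a)] a uniform pseudo-orbit, its jumps, and the values of $\nabla V$ and
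$D^2V$ along it;
\item[(b)] two noisy orbits for the same $V$, with the same uniform initial point
and independent jumps.
\end{itemize}
Its law is at negligible total variation distance from its law in the refreshed
model. Outside an event of negligible probability, any two positions occupied at
different times are far.
\end{lem}

\begin{proof}
We may assume that the interval starts at $t=0$. In the refreshed model, the
substitution $p_0\mapsto p_0+z$, $U_t\mapsto U_t(\cdot-tz)$ preserves the law and
moves all positions at time $t$ by $tz$. So the difference of two positions at
different times is uniform. This proves the last assertion in that model.

We reveal the variables in the order of time. In case (a) we condition on $x_0$
and the jumps, and let $Z_t=(\nabla V,D^2V)(q_t,\theta_t)$. In case (b) we
condition on $x_0$, and let $Z_t$ be the pair of increments of the momenta. The
positions at time $t$ are determined by the $Z_s$ with $s<t$.

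By Lemma \ref{lem:adaptive}, the law of $Z_t$ given the past can be computed as if
the positions had been fixed in advance. For fixed positions, the covariance of
$(Z_s)_{s\le t}$ is $S+\Delta$. Here $S=\mathrm{diag}(S_s)$ is the covariance in
the refreshed model, and $\Delta$ has zero diagonal blocks. We have
$\ell^2\le S\le Cn$, by Lemma \ref{lem:field}(b) in case (a) and because of the
jumps in case (b). If positions at different times are far, then $\|\Delta\|$ is
negligible, by Lemma \ref{lem:field}(a).

Suppose in addition that $|Z_s|\le N$ for $s<t$. By the Gaussian regression
formulas, the conditional mean of $Z_t$ is negligible, and its conditional
covariance differs negligibly from $S_t$. Since $S_t\ge\ell^2$, its conditional
law is at negligible distance from $\mathcal N(0,S_t)$.

Now couple the two models optimally, one step at a time. The probability that they
ever differ is at most the sum of these distances, plus the probability in the
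refreshed model that one of the two conditions fails. Both terms are negligible.
\end{proof}

\subsection{Decay of the Green's function}

\subsubsection{Wegner estimates}

If $A$ is a symmetric $d\times d$ matrix and $s$ is a normal variable with standard
deviation $\varsigma$, then by considering each eigenvalue
\begin{equation}\label{eq:elementary}
\PP\big(\|(A+s\,\Id)^{-1}\|>u\big)\le d/(\varsigma u).
\end{equation}
In the refreshed model the $B_t$ are independent and identically distributed
Gaussian matrices with mean $2\,\Id$. Their covariance is at least $c\eps^2$ for
the Hilbert--Schmidt norm $\|\cdot\|_2$. So if $I$ has length at most $R$, then
$J_I$ contains an independent summand $s\,\Id$ with
$\varsigma\ge c\eps/\sqrt{nR}$. Hence, in the refreshed model,
\begin{equation}\label{eq:polywegner}
\PP(\|G_I\|>u)\le N^2R^2/u .
\end{equation}

The next estimate is weaker, but it holds in the true model at every length.

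\begin{lem}\label{lem:wegner}
Along a uniform pseudo-orbit, for $R\ge R_0$, every interval $I$ of length at most
$2R$, and $u\ge0$,
\[
\PP\big(\log\|G_I\|>R^{3/4}+u\big)\le\exp\big(-\tfrac12R^{3/4}-u\big).
\]
\end{lem}

\begin{proof}
Condition on the jumps, on the state at the first time of $I$, and on
$\nabla V(q_t,\theta_t)$ for $t\in I$. This fixes the points $(q_t,\theta_t)$,
$t\in I$. With the polynomials $\Pi_s$ of Lemma \ref{lem:interp}, put
\[
h(q,\theta)=\sum_{s\in I}\Pi_s(\theta)\sum_{j=1}^n\big(1-\cos(q-q_s)_j\big).
\]
At each of these points, $\nabla h=0$ and $D^2h=\Id$.

The Fourier coefficients of $h$ have absolute sum at most $8nR$, and they vanish
for $|k|_1>CR^{2/3}$. So the Cameron--Martin norm of $h$ for the field $V$
satisfies
\[
\|h\|_V\le\mu^{-1}\Big(\sum_k|\hat h_k|^2/\varpi(k)\Big)^{1/2}
\le\exp\big(N+Cn+CR^{2/3}\big).
\]
By Lemma \ref{lem:adaptive}, under the conditional law $V=sh+V^\perp$, where $s$
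is independent of $V^\perp$ and has standard deviation $1/\|h\|_V$. Thus
$J_I=A-\eps s\,\Id$, with $A$ independent of $s$. Since $R^{2/3}\ge N$, inequality
\eqref{eq:elementary} gives $\PP(\|G_I\|>y)\le y^{-1}\exp(CR^{2/3})$ for all
$y>0$.
\end{proof}

\subsubsection{The initial scale}

\begin{lem}\label{lem:initial}
Along a uniform pseudo-orbit, for each $a$, the probability that
$g(a,a+R_0)>e^{-\lambda R_0}$ is negligible.
\end{lem}

\begin{proof}
By Lemma \ref{lem:compare} we may work in the refreshed model. Take $a=0$ and
$R=R_0$, write $g=g(0,R)$, and let $\phi$ be the density of $B_t$. The change of
variables $(B_t)\mapsto(\Gamma_t)$ in \eqref{eq:product} is triangular with
Jacobian one. So the $\Gamma_t$ have joint density
$\phi(\Gamma_1)\prod_{t\ge2}\phi(\Gamma_t+\Gamma_{t-1}^{-1})$.

Let $O$ be the set of odd $t$ with $3\le t\le R-2$, so that $|O|\ge R/3$. For
$t\in O$ write $\Gamma_t=e^{u_t}\Theta_t$ with $\|\Theta_t\|_2=1$. Let
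$\mathcal G$ be generated by these $\Theta_t$ and by the $\Gamma_t$ with
$t\notin O$. Given $\mathcal G$, the $u_t$ are independent, with densities
proportional to
\begin{equation}\label{eq:density}
e^{un(n+1)/2}\,\phi(e^u\Theta_t+\Gamma_{t-1}^{-1})\,
\phi(\Gamma_{t+1}+e^{-u}\Theta_t^{-1}).
\end{equation}
By \eqref{eq:product}, $g$ is a $\mathcal G$-measurable multiple of
$\prod_{t\in O}e^{-u_t}$.

Call $t\in O$ \emph{tame} if $B_t$, $B_{t+1}$, $\Gamma_{t-1}^{-1}$ and
$\Gamma_t^{-1}$ all have $\|\cdot\|_2\le N^2$. We have
$\|\nabla\log\phi(B)\|_2\le CN^2\|B-2\,\Id\|_2$. So within distance $1$ of a tame
value of $u$, the logarithmic derivative of \eqref{eq:density} is at most $CN^6$
in absolute value. It follows that the normalized density is at most $CN^6$ at
tame values.

Suppose that $\PP(t\text{ is tame}\mid\mathcal G)\ge1/2$. Then $u_t$ avoids any
given interval of length $cN^{-6}$ with conditional probability at least $1/4$.
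Therefore $Y_t=e^{-u_t/4}$ satisfies
$\mathrm{Var}(Y_t\mid\mathcal G)\ge cN^{-12}\E[Y_t\mid\mathcal G]^2$, and so
\begin{equation}\label{eq:gain}
\E[Y_t\mid\mathcal G]\le e^{-cN^{-12}}\,\E[Y_t^2\mid\mathcal G]^{1/2}.
\end{equation}
Let $\mathcal A\in\mathcal G$ be the event that this supposition holds for at
least half of the $t\in O$.

Given $B_1,\dots,B_{s-1}$, the probability that $\|B_s\|_2>N^2$ or
$\|\Gamma_s^{-1}\|_2>N^2$ is at most $Cn^2/N=o(1)$, by \eqref{eq:elementary}. So
there are at most $R/100$ such sites $s$, except with probability $e^{-R}$. In
that case the number $X$ of non-tame sites is at most $R/50<|O|/8$. On the
complement of $\mathcal A$ we have $\E[X\mid\mathcal G]\ge|O|/4$, hence
$\PP(X\ge|O|/8\mid\mathcal G)\ge1/8$. Thus $\PP(\mathcal A^c)\le8e^{-R}$.

Use \eqref{eq:gain} at the sites where it holds and the Cauchy--Schwarz inequality
at the others. Since $\E g^{1/2}\le2NR$ by \eqref{eq:polywegner}, we get
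\[
\E[g^{1/4};\mathcal A]\le e^{-cN^{-12}R}\,(\E g^{1/2})^{1/2}
\le(2NR)^{1/2}e^{-cN^{-12}R}.
\]
As $\lambda=N^{-13}$, Markov's inequality finishes the proof.
\end{proof}

\subsubsection{All scales}

Let $R_k=2^kR_0$. Along the true orbit of a uniform point define
\[
w_s=\big(\log g(s,s+R_0)+\lambda R_0\big)^+
+\sum_{k\ge1}\big(\log\|G_{(s,s+R_k)}\|-R_k^{3/4}\big)^+ ,
\]
so that $w_s=w_0\circ F^s$. The first term vanishes outside an event of negligible
probability, by Lemma \ref{lem:initial}, and it is at most
$2R_0+(\log\|G_{(s,s+R_0)}\|-R_0^{3/4})^+$. Together with Lemma \ref{lem:wegner},
this shows that $\E w_0$ is negligible. By \eqref{eq:maximal}, outside an event of
negligible probability,
\begin{equation}\label{eq:wsum}
\sum_{|s|\le L}w_s\le\lambda L/1000\quad\text{for all }L\ge1 .
\end{equation}
Repeated bisection, using \eqref{eq:submult}, gives
\[
\log g(a,a+R_k)\le-\lambda R_k+R_k\sum_{i\ge1}R_i^{-1/4}+\sum_{a\le s<a+R_k}w_s .
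\]
Here $\sum_iR_i^{-1/4}\le6N^{-15}\le\lambda/8$. So \eqref{eq:wsum} implies
\begin{equation}\label{eq:decay}
g(a,a+R_k)\le e^{-3\lambda R_k/4}\quad\text{for all }k\ge0\text{ and }|a|\le100R_k .
\end{equation}

\begin{prop}\label{prop:green}
Let $\nu=1/R_0$. Consider a uniform pseudo-orbit whose only jump is at time $0$.
For each $T\ge2$, with probability at least $1-N^{-45}$, the Green's function of
$\Lambda=(-T,T)$ satisfies
\begin{equation}\label{eq:green}
\|G_\Lambda(t,s)\|\le R_0^{17}\,e^{-2\nu|t-s|+\nu|s|/2}
\quad\text{for all }t,s\in\Lambda .
\end{equation}
\end{prop}

\begin{proof}
Let $R(t)$ be the least $R_k$ with $R_k\ge|t|/32$. Either $R(t)=R_0$ or
$R(t)<|t|/16$. Put $I_t=(t-R(t),t+R(t))\cap\Lambda$. With the stated probability,
the following hold for all $t\in\Lambda$:
\begin{itemize}
\item[(1)] $g(t-R(t),t)$ and $g(t,t+R(t))$ are at most $e^{-3\lambda R(t)/4}$;
\item[(2)] $\|G_{I_t}\|\le\exp(R(t)^{3/4})$;
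\item[(3)] $\|G_{I_t}\|\le R_0^{16}$ if $|t|\le R_0^5$.
\end{itemize}
For $|t|\le32R_0$, property (1) follows from Lemma \ref{lem:initial}. For the
other $t$, both intervals lie on one side of $0$. There the pseudo-orbit agrees
with the true orbit of one of the uniform points $x_0$ and $F^{-1}x_1$, and
\eqref{eq:decay} applies. Property (2) follows by summing Lemma \ref{lem:wegner}
over $t$. By Lemma \ref{lem:compare} and \eqref{eq:polywegner}, property (3) fails
with probability at most $3R_0^5\cdot N^2R_0^{10}/R_0^{16}\le3N^{-58}$, plus a
negligible term.

Fix $s$, and let $H=\max_t\|G_\Lambda(t,s)\|e^{2\nu|t-s|}$. Apply
\eqref{eq:resolvent} with $I=I_t$. A boundary term occurs only when
$t\pm R(t)\in\Lambda$. By \eqref{eq:edge}, (1) and (2), its first factor is then
at most $e^{-\lambda R(t)/2}$. Since $2e^{-\lambda R(t)/2+2\nu R(t)}\le1/2$, we
obtain
\[
H\le2\max\big\{\|G_{I_t}\|\,e^{2\nu R(t)}:\ |t-s|<R(t)\big\}.
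\]
For such $t$ we have $R(t)\le\max(R_0,|s|/15)$, so
$e^{2\nu R(t)}\le e^{2+\nu|s|/4}$. If $|t|\le R_0^5$ we use (3). Otherwise
$|s|\ge R_0^5/2$, and (2) gives
$\|G_{I_t}\|\le\exp(|s|^{3/4})\le e^{\nu|s|/4}$. In both cases
$H\le R_0^{17}e^{\nu|s|/2}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:shadow}}\label{sec:shadow}

By \eqref{eq:transfer} and \eqref{eq:decay} with $a=0$, the map $DF^{R_k}(x)$
expands every vector of the $n$-dimensional space $\{dq=0,\ d\theta=0\}$ by at
least $e^{3\lambda R_k/4}$, for all $k$. By Oseledets' theorem the exponents are
the growth rates of the singular values. This proves the second assertion.

For the first assertion, fix $V$ with $\|D^3V\|\le n^3$ everywhere, and fix
$\zeta$ with $|\zeta|\le N\ell$. By Lemma \ref{lem:field}(d) this excludes an event
of negligible probability. To each $x\in M$ associate the pseudo-orbit with $x_0=x$
and the single jump $\zeta_0=\zeta$. Let $M_T$ be the set of $x$ for which
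\eqref{eq:green} holds.

\subsubsection{The shadowing orbit}

Let $x\in M_T$. A sequence $q_t+u_t$ with $u_{\pm T}=0$ is a true orbit if and only
if
\begin{equation}\label{eq:fixed}
u=G_\Lambda\big(\zeta\delta_0+Q(u)\big),
\end{equation}
where, omitting the argument $\theta_t$,
\[
Q(u)_t=\eps\big[\nabla V(q_t+u_t)-\nabla V(q_t)-D^2V(q_t)u_t\big].
\]
We use the norm $\|u\|_\nu=\max_t|u_t|e^{\nu|t|}$. By \eqref{eq:green},
\[
\|G_\Lambda(t,s)\|\le R_0^{17}e^{-\nu|t|+3\nu|s|/2},
\qquad\text{and}\qquad \sum_se^{-\nu|s|/2}\le5R_0 .
\]
So on the ball $\mathcal B=\{\|u\|_\nu\le R_0^{-19}\}$ the map $G_\Lambda Q$ has
Lipschitz constant at most $5n^3/R_0\le1/2$. Also
$\|G_\Lambda\zeta\delta_0\|_\nu\le NR_0^{-23}$. Hence \eqref{eq:fixed} has a unique
solution in $\mathcal B$, and $\|u\|_\nu\le R_0^{-22}$. Let $\Phi_T(x)$ be the
state at time $0$ of the resulting true orbit.

\subsubsection{The shadowing map almost preserves volume}

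The map $\Phi_T$ is injective on $M_T$. Indeed, suppose that
$\Phi_T(x)=\Phi_T(x')$. Then suitable lifts of the two pseudo-orbits differ by a
sequence $u''\in\mathcal B$ that vanishes at $\pm T$. They have the same jump, so
$u''=G_\Lambda Q(u'')$, and therefore $u''=0$.

Let $J'_\Lambda$ be the linearized operator along the shadowing orbit. Then
$J'_\Lambda-J_\Lambda$ is block diagonal, with blocks of norm at most
$n^3R_0^{-22}e^{-\nu|s|}$. By \eqref{eq:green}, the trace norm of
$G_\Lambda(J'_\Lambda-J_\Lambda)$ is at most $Cn^4R_0^{-3}$. Thus
$|\det J_\Lambda/\det J'_\Lambda|\in[1/2,2]$.

On each fiber consider the map $x\mapsto(q_{-T},q_T)$, in lifted coordinates. The
map $x\mapsto(q_{-T},q_{-T+1})$ preserves volume. So, by the remark following
\eqref{eq:transfer}, our map has Jacobian $|\det J_\Lambda|$ for pseudo-orbits and
$|\det J'_\Lambda|$ for true orbits. By uniqueness in $\mathcal B$, near each point
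of $M_T$ the map $\Phi_T$ is the restriction of the first map followed by a local
inverse of the second. Its Jacobian is therefore at least $1/2$, and
\begin{equation}\label{eq:ac}
\Leb\{x\in M_T:\Phi_T(x)\in S\}\le2\,\Leb(S)\quad\text{for all measurable }S .
\end{equation}

\subsubsection{Comparison of time averages}

Let $\varphi$ be a Lipschitz function on $M$. Uniformly for $x\in M_T$,
\[
A_T^-\varphi(\Phi_Tx)=A_T^-\varphi(x)+O(1/T),\qquad
A_T^+\varphi(\Phi_Tx)=A_T^+\varphi(F_\zeta x)+O(1/T).
\]
As $T\to\infty$, the difference $A_T^+\varphi-A_T^-\varphi$ tends to zero in
measure. By \eqref{eq:ac}, for every $\delta>0$,
\[
\Leb\Big\{x\in M_T:\Big|\int\varphi\,de(x)-\int\varphi\,de(F_\zeta x)\Big|>\delta\Big\}
\longrightarrow0 .
\]
Countably many pairs $(\varphi,\delta)$ exhaust the set
$S_\zeta=\{x:e(x)\ne e(F_\zeta x)\}$. So $\Leb(S_\zeta\cap M_T)\to0$, and
\[
\Leb(S_\zeta)\le\liminf_{T\to\infty}\Leb(M\setminus M_T).
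\]
We integrate over $V$ and $\zeta$, and apply Fatou's lemma and Proposition
\ref{prop:green}. \qed

\subsection{Proof of Lemma \ref{lem:spread}}\label{sec:spread}

Put $m_1=\lceil N^3\rceil$ and $m=2m_1$.

\smallskip
\emph{Outline.} An entropy argument shows that the two ends $x_0,x_m$ of a noisy
orbit have almost the same distant future. We then redraw the force along the
second half of that orbit. For the new potential, $x_0$ and $x_m$ are independent
uniform points. Their futures have hardly changed, because other noisy orbits stay
far from the places where the force was redrawn. We begin with the estimate needed
for this last step.

\subsubsection{Separation of two noisy orbits}

\begin{lem}\label{lem:separate}
Let $q_t,q_t'$ be the positions of two noisy orbits as in Lemma
\ref{lem:compare}(b). Outside an event of negligible probability, $q_t$ and $q_t'$
are far for all $m_1\le t<m$.
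\end{lem}

\begin{proof}
We may work in the refreshed model. The difference $D_t=q_t'-q_t\in\T^n$ satisfies
$D_{t+1}=2D_t-D_{t-1}+\eta_t$. Given the past, $\eta_t$ is a centered Gaussian
vector whose covariance $\Sigma(D_t)$ satisfies, by Lemma \ref{lem:field}(c),
\[
\Sigma(D)\ge\big(c\eps^2\min(|D|^2,1)+\ell^2\big)\Id .
\]
Here $|D|$ is the Euclidean distance from $0$ in $\T^n$.

On functions $f(a,b)\in L^2(\T^n\times\T^n)$, let $P_1$ be the convolution in $a$
with $\mathcal N(0,\Sigma(b))$, and let $P_2$ be the convolution in $b$ with
$\mathcal N(0,\Sigma(a))$. Both are self-adjoint, and $0\le P_i\le1$. Let $U$ be
the unitary operator $Uf(a,b)=f(b,2b-a)$. The Markov operator of the chain
$(D_{t-1},D_t)$ equals both $P_1U$ and $UP_2$. Its square is therefore
$UP_2P_1U$.

Put $\mathcal E(f)=\sum_i\langle f,(1-P_i)f\rangle$. We claim that
\begin{equation}\label{eq:poincare}
\mathrm{Var}(f)\le C\eps^{-2}\mathcal E(f).
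\end{equation}

The operator $P_1$ multiplies the $k$-th Fourier coefficient in $a$ by a factor at
most $\exp(-c\eps^2\min(|b|^2,1)|k|^2)$. Let $\Omega=\{|a|>1\}\subset\T^n$, a set
of measure at least $1/2$. On $\{b\in\Omega\}$, the squared $L^2$ distance between
$f$ and its $a$-average $f_1(b)$ is at most $C\eps^{-2}\mathcal E(f)$. The same
holds on $\{a\in\Omega\}$ for the $b$-average $f_2(a)$. Comparing $f_1(b)$ with
$f_2(a)$ on $\Omega\times\Omega$, we see that on $\Omega$ both are this close to
one constant. Subtracting that constant from $f$, we have
\[
\int_{\max(|a|,|b|)>1}f^2\le C\eps^{-2}\mathcal E(f).
\]

For $0<|b|\le1$, split $f(\cdot,b)$ into the frequencies with
$|k|_\infty\le1/|b|$ and the remaining ones. The second part, integrated over $b$,
has squared norm at most $C\eps^{-2}\mathcal E(f)$. The square of the first part is
at most $(3/|b|)^n\|f(\cdot,b)\|^2$ at every point, and the set $\{|a|\le|b|\}$ has
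measure at most $(|b|/\pi)^n$. Hence
\[
\int_{|a|\le|b|\le1}f^2\le2(3/\pi)^n\|f\|^2+C\eps^{-2}\mathcal E(f).
\]
The same holds with $a$ and $b$ exchanged. Adding the three bounds gives
\eqref{eq:poincare} for large $n$.

If $f$ has mean zero and $f'=P_1f$, then
\[
\|f\|^2-\|P_2f'\|^2\ge\mathcal E(f')\ge c\eps^2\|f'\|^2\ge c\eps^2\|P_2f'\|^2 .
\]
So two steps of the chain contract functions of mean zero by the factor
$(1+c\eps^2)^{-1/2}$. The density of $(D_1,D_2)$ is at most $(C/\ell)^{2n}$. For
$t\ge m_1$, the law of $D_t$ is thus within $\exp(Cn\log N-cN)$ of the uniform
law. This is negligible.
\end{proof}

\subsubsection{The two ends of a noisy orbit have the same future}

Let $i(t)\ge0$ be the expected relative entropy of $P_V^t(x,\cdot)$ with respect to
the Lebesgue measure of its fiber, for uniform $x$. After two steps the density is
at most $(C/\ell)^{2n}$, and this bound persists. So $i(t)\le N$ for $t\ge2$.

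For a uniform noisy orbit,
$P_V^{\tau+m}(x_0,\cdot)=\E[P_V^\tau(x_m,\cdot)\mid V,x_0]$. Hence
$i(\tau)-i(\tau+m)$ is the expected relative entropy of $P_V^\tau(x_m,\cdot)$ with
respect to $P_V^{\tau+m}(x_0,\cdot)$. By telescoping, this is at most $N^{-6}$ for
some $\tau\in\{m,2m,\dots,\lceil N^7\rceil m\}$. Fix such a $\tau$, and note that
$\tau+m\le N^{11}$. By Pinsker's inequality, relative entropy dominates the squared
total variation distance. So
\begin{equation}\label{eq:entropy}
\E\,\|P_V^{\tau+m}(x_0,\cdot)-P_V^\tau(x_m,\cdot)\|_{\TV}\le N^{-3}.
\end{equation}

\subsubsection{Redrawing the force}

Let $v\,\Id$ be the covariance of $\nabla V$ at a point. Take $V$, a uniform point
$x_0$ and Gaussian jumps as for a noisy orbit. Define a path by
\[
p_{t+1}=p_t-\eps f_t+\zeta_t,\qquad q_{t+1}=q_t+p_{t+1},\qquad y_t=(q_t,\theta_t).
\]
For $t<m_1$ we take $f_t=\nabla V(y_t)$. For $m_1\le t<m$ we take $f_t$ of law
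$\mathcal N(0,v\,\Id)$, independently of everything else.

Given $V$ and the first half of the path, the lift of $(q_m,p_m)$ is Gaussian, with
covariance at least $c\eps^2m_1\Id\ge cN\,\Id$. Therefore
\begin{equation}\label{eq:indep}
\text{the laws of $(V,x_0,x_m)$ and $(V,x,x')$ are at negligible distance,}
\end{equation}
where $x,x'$ are as in the statement of the lemma.

Let $\mathsf K$ be the covariance matrix of $(\nabla V(y_t))_{0\le t<m}$, computed
for fixed points $y_t$. It is invertible, because the points are distinct and $V$
contains every Fourier mode. Define
\[
V^*=V+h,\qquad h(y)=\sum_{0\le t<m}a_t\cdot\mathrm{Cov}\big(\nabla V(y_t),V(y)\big),
\qquad a=\mathsf K^{-1}\big(f_t-\nabla V(y_t)\big)_t,
\]
where the covariances are again computed for fixed points. Then
$\nabla V^*(y_t)=f_t$ for all $0\le t<m$. We claim that
\begin{itemize}
\item[$(*)$] the joint law of $V^*$ and the path is at negligible distance from
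the joint law of a potential and a uniform noisy orbit of that potential.
\end{itemize}

To see this, consider the data $\mathcal D=(x_0,(\zeta_t,f_t)_{0\le t<m})$. By
Lemma \ref{lem:compare}(a), applied up to time $m_1$, its law is at negligible
distance from its law in the refreshed model. The same is true for the data of a
genuine noisy orbit, by that lemma applied up to time $m$.

It remains to compare the conditional laws given $\mathcal D$. By Lemma
\ref{lem:adaptive}, given $\mathcal D$ the function $V$ is the Gaussian field
conditioned on its gradients at the first $m_1$ points. Its residual after
regression on all $m$ gradients is not affected by this conditioning. Now $V^*$ is
this residual plus the regression function with values $f_t$. So $V^*$ is the
field conditioned on $\nabla V^*(y_t)=f_t$ for all $0\le t<m$. By Lemma
\ref{lem:adaptive}, this is also the conditional law for a genuine noisy orbit.
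This proves $(*)$.

\subsubsection{The futures do not notice the change}

Outside an event of negligible probability, the points $q_t$, $0\le t<m$, are
pairwise far, and $|f_t-\nabla V(y_t)|\le N$. Then $\mathsf K-v\,\Id$ is
negligible. Since $f_t-\nabla V(y_t)=0$ for $t<m_1$, the coefficients $a_t$ are
negligible for $t<m_1$. The others are at most $CN$. By Lemma \ref{lem:field}(a),
$\nabla h(q,\theta)$ is negligible unless $q$ belongs to
\[
\mathcal Z=\{q:\ q\text{ is not far from }q_t\text{ for some }m_1\le t<m\}.
\]

Outside $\mathcal Z$, one step of a noisy orbit for $V^*$ and one step for $V$ are
at total variation distance at most $|\nabla h|/\ell$, which is negligible. So for
$t\le N^{11}$, the distance between $P_{V^*}^t(z,\cdot)$ and $P_V^t(z,\cdot)$ is at
most a negligible term plus the probability that a new noisy orbit for $V^*$,
started at $z$, meets $\mathcal Z$ within $t$ steps.

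By $(*)$, we may estimate the expectation of this probability as if the path were a
genuine noisy orbit of $V^*$.
\begin{itemize}
\item For $z=x_m$, the new orbit is a continuation of the path. It avoids
$\mathcal Z$ up to a negligible probability, by Lemma \ref{lem:compare}(a).
\item For $z=x_0$, we have two noisy orbits with the same initial point. Up to a
negligible probability, positions at different times are far by Lemma
\ref{lem:compare}(b), and positions at equal times in $[m_1,m)$ are far by Lemma
\ref{lem:separate}.
\end{itemize}

By $(*)$, inequality \eqref{eq:entropy} holds for $(V^*,x_0,x_m)$ up to a
negligible error. We have just shown that $V^*$ can be replaced by $V$ in it, at a
negligible cost. By \eqref{eq:indep}, we can then replace $(x_0,x_m)$ by $(x,x')$.
\qed

\begin{rem}\label{rem:periodic}
Lemma \ref{lem:compare} also holds for $\mu=0$, and it gives an approximate ergodic
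theorem in that case. Let $\varphi(q,p)$ be measurable and chosen independently of
$V$, with $|\varphi|\le1$ and mean zero. In the refreshed model, its correlations at
time lags $\ge m_1$ are negligible, by the argument for \eqref{eq:indep}. So
$\E\|A_T^+\varphi\|_{L^2}^2\le CN^{-3}$ for $T=\lceil N^6\rceil$. The infinite time
average $\bar\varphi$ is an orthogonal projection of $A_T^+\varphi$. Hence
$\E\|\bar\varphi\|_{L^2}^2\le CN^{-3}$. This does not exclude invariant sets that
depend on $V$, and we do not claim Theorem \ref{thm:main} for $\mu=0$.
\end{rem}

\appendix

\section{The Gaussian potential}

\begin{lem}\label{lem:field}
The following hold for all $0\le\mu\le1$ and large $n$.
\begin{itemize}
\item[(a)] Every partial derivative of $K$ of order at most $4$ is bounded in
absolute value by $CK$.
\item[(b)] At a given point, $\nabla V$ and $D^2V$ are independent. The covariance
of $\nabla V$ is $v\,\Id$, with $v=-\kappa''(0)>0$. The covariance of $D^2V$, on
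symmetric matrices with the norm $\|\cdot\|_2$, lies between $c$ and $Cn$.
\item[(c)] The covariance of $\nabla V(q+D,\theta)-\nabla V(q,\theta)$ is at least
$c\min(|D|^2,1)\,\Id$.
\item[(d)] Let $0\le\rho\le\sigma/2$. With probability at least $1-e^{-n}$, the
norms of $\nabla V$, $D^2V$, $D^3V$ are at most $n^3$ on $\T^{n+2}$, and
$|V|\le ne^{C\rho^2n}$ on the complex strip of width $\rho$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) holds because $\kappa$ is smooth and positive.

For (b), let $k\in\Z^n$ have law $\varpi$. Its coordinates are independent and
symmetric. For $z\in\R^n$ and a symmetric matrix $A$, the variance of
$z\cdot\nabla V+\mathrm{tr}(A\,D^2V)$ is
\[
\E(z\cdot k)^2+\E(k\cdot Ak)^2
=v|z|^2+v^2(\mathrm{tr}A)^2+\mathrm{Var}(k_1^2)\sum_iA_{ii}^2+4v^2\sum_{i<j}A_{ij}^2 .
\]

The covariance in (c) is $2(v\,\Id+D^2K(D))$. From
$\log\kappa(u)=\mathrm{const}+2\sum_{j\ge1}r^j\cos(ju)/j$ we get
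$(\log\kappa)''\ge(\log\kappa)''(0)=-v$. Hence
\[
D^2K=K\big(\nabla\log K\otimes\nabla\log K+D^2\log K\big)\ge-vK\,\Id .
\]
It remains to note that $K(D)\le e^{-c|D|^2}$.

For (d) we use two standard bounds for a continuous centered Gaussian field $Y$ on
a compact set \cite[Theorems 1.3.3 and 2.1.1]{AdlerT}. Dudley's bound is
$\E\sup Y\le C\int_0^\infty\sqrt{\log\mathsf N(u)}\,du$, where $\mathsf N(u)$ is
the covering number for the $L^2$ distance of the field. The Borell--TIS inequality
is $\PP(\sup Y>\E\sup Y+u)\le\exp(-u^2/(2\sup\mathrm{Var}\,Y))$.

Suppose that a field on $\T^{n+2}$ has variance at most $C$ and $L^2$ increments at
most $C\sqrt n\,|y-y'|$. Then $\E\sup Y\le C\sqrt{n\log n}$, and $\sup|Y|\le n/2$
except with probability $e^{-cn^2}$. This applies to each partial derivative of $V$
of order at most $3$. It also applies to the real and imaginary parts of
$\kappa(2i\rho)^{-(n+2)/2}V$ on each of the $2^{n+2}$ tori
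$\{\mathrm{Im}\,y_j=\pm\rho\}$. Since $\kappa(2i\rho)\le e^{C\rho^2}$, a union
bound and the maximum principle give (d).
\end{proof}

\begin{lem}\label{lem:adaptive}
Let $Y$ be a Gaussian element of a separable Banach space. Let $L_1,\dots,L_T$ be
continuous linear maps of finite rank, where $L_t$ depends measurably on
$L_1Y,\dots,L_{t-1}Y$ and on auxiliary variables independent of $Y$. Given these
variables and all the values $L_tY$, the law of $Y$ is the Gaussian conditional law
computed as if the $L_t$ had been fixed in advance.

In particular, let $h\ne0$ be a Cameron--Martin vector annihilated by all the
$L_t$. Then, conditionally, $Y=sh+Y^\perp$, where $s$ is normal with standard
deviation $1/\|h\|$ and is independent of $Y^\perp$.
\end{lem}

\begin{proof}
Given the auxiliary variables and the first $t-1$ values, the map $L_t$ is fixed.
So the next step is an ordinary Gaussian conditioning, and the first assertion
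follows by induction. For fixed $L_t$, the coordinate of $Y$ along $h$ is
independent of the remainder $Y^\perp$, and $L_tY=L_tY^\perp$. This gives the
second assertion.
\end{proof}

\section{Interpolation along the rotation}

\begin{lem}\label{lem:interp}
Let $I$ have length at most $2R$, and let $\theta_t=\theta_0+t\omega$. There are
real trigonometric polynomials $\Pi_s$ on $\T^2$, $s\in I$, of degree at most
$CR^{2/3}$, such that $\Pi_s(\theta_t)=\delta_{st}$ for $t\in I$. The Fourier
coefficients of each $\Pi_s$ have absolute sum at most $2$.
\end{lem}

\begin{proof}
By \eqref{eq:dioph}, the points $\theta_t$, $t\in I$, are $\delta$-separated, with
$\delta=cR^{-2/3}$. The function
\[
\psi(\theta)=\prod_{j=1,2}\Big(\frac{\sin(L\theta^j/2)}{L\sin(\theta^j/2)}\Big)^4
\]
is a trigonometric polynomial of degree at most $2L$ in each variable. Its Fourier
coefficients are non-negative and have sum $\psi(0)=1$. It satisfies
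$\psi(\theta)\le C(L|\theta|)^{-4}$.

At most $Cj$ of the points lie at distance between $j\delta$ and $(j+1)\delta$ from
a given one. So $\sum_{t\ne s}\psi(\theta_t-\theta_s)\le C(L\delta)^{-4}$, which is
at most $1/2$ for a suitable integer $L\le CR^{2/3}$. The symmetric matrix
$(\psi(\theta_t-\theta_s))_{s,t\in I}$ then has an inverse $(b_{st})$ with
$\sum_t|b_{st}|\le2$. Take $\Pi_s(\theta)=\sum_tb_{st}\psi(\theta-\theta_t)$.
\end{proof}

\begin{thebibliography}{BDKY15}

\bibitem[AT07]{AdlerT} R.~J. Adler and J.~E. Taylor.
\emph{Random Fields and Geometry}. Springer, 2007.

\bibitem[Arn64]{Arnold} V.~I. Arnold.
Instability of dynamical systems with several degrees of freedom.
\emph{Soviet Math. Dokl.}, 5:581--585, 1964.

\bibitem[BDKY15]{BDKY} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin.
Disorder, entropy and harmonic functions. \emph{Ann. Probab.}, 43, 2015.

\bibitem[BT19]{BergerT} P.~Berger and D.~Turaev.
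On Herman's positive entropy conjecture. \emph{Adv. Math.}, 349, 2019.

\bibitem[BKZ16]{BKZ} P.~Bernard, V.~Kaloshin, and K.~Zhang.
Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant
cylinders. \emph{Acta Math.}, 217, 2016.

\bibitem[BXY17]{BXY} A.~Blumenthal, J.~Xue, and L.-S. Young.
Lyapunov exponents for random perturbations of some area-preserving maps including
the standard map. \emph{Ann. of Math.}, 185, 2017.

\bibitem[CX15]{ChengXue} C.-Q. Cheng and J.~Xue.
Arnold diffusion in nearly integrable Hamiltonian systems of arbitrary degrees of
freedom. arXiv:1503.04153.

\bibitem[CS19]{ChulaevskyS} V.~Chulaevsky and S.~Sodin.
Anderson localisation in stationary ensembles of quasiperiodic operators.
arXiv:1906.05752.

\bibitem[EPR22]{EncisoPR} A.~Enciso, D.~Peralta-Salas, and \'A.~Romaniega.
Non-integrability and chaos for natural Hamiltonian systems with a random
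potential. arXiv:2204.05964.

\bibitem[FMV91]{FalcioniMV} M.~Falcioni, U.~Marini Bettolo Marconi, and A.~Vulpiani.
Ergodic properties of high-dimensional symplectic maps.
\emph{Phys. Rev. A}, 44:2263, 1991.

\bibitem[Fer23]{Fermi} E.~Fermi.
Beweis, dass ein mechanisches Normalsystem im allgemeinen quasi-ergodisch ist.
\emph{Phys. Z.}, 24, 1923.

\bibitem[FS75]{FroeschleS} C.~Froeschl\'e and J.-P. Scheidecker.
Stochasticity of dynamical systems with increasing number of degrees of freedom.
\emph{Phys. Rev. A}, 12, 1975.

\bibitem[FS83]{FrohlichS} J.~Fr\"ohlich and T.~Spencer.
Absence of diffusion in the Anderson tight binding model for large disorder or low
energy. \emph{Comm. Math. Phys.}, 88, 1983.

\bibitem[GLS20]{GLS} M.~Gidea, R.~de~la Llave, and T.~M. Seara.
A general mechanism of diffusion in Hamiltonian systems: qualitative results.
\emph{Comm. Pure Appl. Math.}, 73, 2020. arXiv:1405.0866.

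\bibitem[Gul26]{Gulkanov} A.~Gulkanov.
The Arnold diffusion conjecture for generic analytic Hamiltonian systems with three
or more degrees of freedom. arXiv:2612.36634.

\bibitem[KZ20]{KZ} V.~Kaloshin and K.~Zhang.
\emph{Arnold Diffusion for Smooth Systems of Two and a Half Degrees of Freedom}.
Princeton University Press, 2020.

\bibitem[KP80]{KestenP} H.~Kesten and G.~C. Papanicolaou.
A limit theorem for stochastic acceleration. \emph{Comm. Math. Phys.}, 78, 1980.

\bibitem[Kr\"u09]{Krueger} H.~Kr\"uger.
Multiscale analysis for ergodic Schr\"odinger operators and positivity of Lyapunov
exponents. arXiv:0905.1791.

\bibitem[MS04]{MarcoS} J.-P. Marco and D.~Sauzin.
Wandering domains and random walks in Gevrey near-integrable systems.
\emph{Ergodic Theory Dynam. Systems}, 24, 2004.

\bibitem[Ope26]{OpenAI} OpenAI.
Positive metric entropy for the standard map at large parameters.
Preprint, github.com/openai/math, 2026.

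\bibitem[Pes77]{Pesin} Ya.~B. Pesin.
Characteristic Lyapunov exponents and smooth ergodic theory.
\emph{Russian Math. Surveys}, 32, 1977.

\bibitem[Sch09]{Schenker} J.~Schenker.
Eigenvector localization for random band matrices with power law band width.
\emph{Comm. Math. Phys.}, 290, 2009.

\bibitem[SS14]{ShamisS} M.~Shamis and T.~Spencer.
Bounds on the Lyapunov exponent via crude estimates on the density of states.
arXiv:1407.6433.

\bibitem[Sli26]{Slijepcevic} S.~Slijep\v{c}evi\'c.
Positivity of metric entropy of the standard map at large parameters.
arXiv:2611.09361.

\end{thebibliography}
\end{document}
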